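\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbf E}\def\P{\mathbf P}\def\M{\mathbb M}
\def\F{\mathcal F}\def\cE{\mathcal E}\def\cK{\mathcal K}\def\cV{\mathcal V}
\def\sB{\mathsf B}\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}

\title{\bf The phase transition for pathwise uniqueness\\ of super-Brownian motion\\ with $\alpha$-stable branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $1<\alpha<2$, the density of super-Brownian motion with $\alpha$-stable branching solves
\[
\frac{\partial X_t(x)}{\partial t}=\frac12\Delta X_t(x)+X_{t-}(x)^{1/\alpha}\dot L_t(x),\qquad t>0,\ x\in\R,
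\]
where $\dot L$ is a spectrally positive $\alpha$-stable white noise. Yang and Zhou (2017) proved pathwise uniqueness of nonnegative solutions for $\alpha<\sqrt5-1$. We settle the problem for every $\alpha$. There is a critical index $\alpha_c$, with $1.816<\alpha_c<2$, such that from any nonzero finite initial measure pathwise uniqueness holds if and only if $\alpha\le\alpha_c$. The index $\alpha_c$ is the unique value at which the lead eigenvalue of an Ornstein--Uhlenbeck operator equals one. The killing rate of this operator is built from the very singular solution of $\partial_tv=\frac12v''-v^\alpha$.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let $1<\alpha<2$. Super-Brownian motion with branching mechanism $u^\alpha$ is the scaling limit of critical branching Brownian particles whose offspring law is attracted to an $\alpha$-stable law. On the line it has a density at each fixed positive time. Mytnik (2002) \cite{M02} showed that this density is a weak solution, unique in law, of
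\begin{equation}\label{spde}
\frac{\partial X_t(x)}{\partial t}=\frac12\Delta X_t(x)+X_{t-}(x)^{\beta}\dot L_t(x),\qquad \beta=1/\alpha,
\end{equation}
and left pathwise uniqueness open. Yang and Zhou (2017) \cite{YZ} combined a Yamada--Watanabe argument with the spatial regularity of solutions, and obtained pathwise uniqueness for \eqref{spde} when $\alpha<\sqrt5-1\approx1.236$. They also treated other monotone H\"older coefficients, and Maitra \cite{Mai} studied uniqueness in law for other powers. We know of no larger range for \eqref{spde} in the literature, and of no nonuniqueness result for any $\alpha<2$.

The case $\alpha=2$ corresponds to the equation $\partial_tX=\frac12\Delta X+\sqrt X\dot W$ of Konno and Shiga \cite{KS} and Reimers \cite{Rei}, with Gaussian noise. For signed solutions and general H\"older coefficients the Gaussian threshold is $3/4$; see Mytnik and Perkins (2011) \cite{MP11}, Mueller, Mytnik and Perkins (2014) \cite{MMP14}, and Li, Xiong and Yang (2026) \cite{LXY}. For nonnegative solutions of the square-root equation, Chen (2015) \cite{Chen} proved pathwise nonuniqueness in the presence of immigration. Li and Sun (2026) \cite{LS} have now proved it without immigration, for the initial function $(1-|x|)^+$.

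Thus uniqueness holds near $\alpha=1$ and fails at the Gaussian endpoint. We show that the transition occurs strictly inside the stable range, we characterize the transition point, and we decide the critical case.

Let $M(\R)$ be the space of finite measures on $\R$ with the weak topology. Put $m(dz)=\Gamma(-\alpha)^{-1}z^{-1-\alpha}dz$ on $(0,\infty)$, so that $\int(e^{-uz}-1+uz)\,m(dz)=u^\alpha$.

\begin{definition}
Let $N(ds,dz,dx)$ be an $(\F_t)$-Poisson random measure with intensity $ds\,m(dz)\,dx$, and let $L(ds,dx)=\int z\,\tilde N(ds,dz,dx)$. A \emph{solution} of \eqref{spde} from $\mu\in M(\R)$ is an adapted c\`adl\`ag $M(\R)$-valued process $X$, absolutely continuous for $\P\otimes ds$-almost every $(\omega,s)$, such that for each Schwartz function $f$,
\[
\<X_t,f\>=\<\mu,f\>+\frac12\int_0^t\<X_s,f''\>ds+\int_0^t\!\!\int X_{s-}(x)^\beta f(x)\,L(ds,dx),\qquad t\ge0 .
\]
Here $X_{s-}(x)$ is a predictable version of the density. \emph{Pathwise uniqueness holds from $\mu$} if any two solutions from $\mu$, with the same filtration and the same noise, are indistinguishable.
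\end{definition}

\subsection{The main results and approaches}

Throughout, $a=1/(\alpha-1)$. By Brezis, Peletier and Terman \cite{BPT}, for $1<\alpha\le2$ there is a unique positive even solution of
\begin{equation}\label{ode}
\tfrac12F''+\tfrac y2F'+aF-F^\alpha=0,\qquad \lim_{|y|\to\infty}|y|^{2a}F(y)=0,
\end{equation}
and $F(y)\sim C|y|^{2a-1}e^{-y^2/2}$ at infinity. The function $W_t(x)=t^{-a}F(x/\sqrt t)$ is the very singular solution of $\partial_tv=\frac12v''-v^\alpha$. Let $\gamma$ be the standard Gaussian law. For bounded continuous $\cV\ge0$ put
\[
\Lambda(\cV)=\inf\Big\{\int\big(\tfrac12f'^2+\cV f^2\big)d\gamma:\ \int f^2d\gamma=1\Big\}.
\]
This is the lowest eigenvalue of $-\mathcal A+\cV$ in $L^2(\gamma)$, where $\mathcal Af=\frac12f''-\frac y2f'$. Define
\[
G=F^{\alpha-1},\qquad \lambda=\lambda(\alpha)=\Lambda(\alpha G).
\]

\begin{theorem}[The critical index]\label{T1}
The function $\lambda$ is continuous and strictly decreasing on $(1,2]$. The equation $\lambda(\alpha_c)=1$ has a unique root, and
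\[
1+\sqrt{2/3}<\alpha_c<2 .
\]
\end{theorem}

\begin{theorem}[Pathwise uniqueness]\label{T2}
If $1<\alpha\le\alpha_c$, then pathwise uniqueness holds for \eqref{spde} from every $\mu\in M(\R)$, and a strong solution exists. Solutions $X,Y$ from $\mu,\nu$ with the same noise satisfy $\E\|X_t-Y_t\|\le\|\mu-\nu\|$ in total variation norm, and $X\le Y$ if $\mu\le\nu$.
\end{theorem}

\begin{theorem}[Pathwise nonuniqueness]\label{T3}
If $\alpha_c<\alpha<2$, then pathwise uniqueness fails for \eqref{spde} from every nonzero $\mu\in M(\R)$.
\end{theorem}

\begin{remark}
(i) We have $1+\sqrt{2/3}=1.8164\ldots$. We know no closed form for $\alpha_c$. The numerical estimate $\lambda(2)\approx0.89$ reported in \cite{HP} suggests a value near $1.9$; this is neither proved nor used here.

(ii) Uniqueness in law holds on both sides of $\alpha_c$. The transition concerns only the possible couplings of two solutions through a common noise.
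\end{remark}

The following heuristic explains the criterion. Tile space-time by boxes of width $r$ and duration $r^2$. About $r^{2\lambda-2a-2}$ of them meet the boundary of the zero set of $X$, and such a box carries mass of order $r^{2a}$. Elsewhere the coefficient is locally Lipschitz or the solution vanishes. The total mass available to create a difference between two solutions at scale $r$ is therefore $r^{2\lambda-2}$.

For Theorem \ref{T2} we prove that this quantity bounds the growth of $\E\|X_t-Y_t\|$. That is enough when $\lambda>1$. At $\lambda=1$ we need an extra factor $o(1)$. To each space-time point we attach a martingale that measures how likely the point is to lie on the boundary. The geometric mean of the martingales of $X$ and $Y$ is a supermartingale, and it loses a definite amount at each scale where a difference can be created. Since its total loss is finite, the loss at scale $r$ tends to zero.

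For Theorem \ref{T3} we argue by contradiction. Uniqueness from one nonzero measure gives a monotone strong flow from all measures. For this flow we show that extra mass $\delta$ becomes macroscopic with probability at least $\delta^{1+o(1)}$. We then resample a fraction $\eps$ of the atoms of the noise, and let $u(\eps)$ measure the probability of a macroscopic change. The existence of the flow forces $u(\eps)\to0$. But a solution contains about $r^{2\lambda-2a-2}$ isolated islands of width $r$, and each is a small copy of the whole system. This yields $u(\eps)\ge r^{2\lambda-2+o(1)}u(\eps)$, which is impossible if $\lambda<1$.

\subsection{Comments on the methods}

Mueller, Mytnik and Perkins (2017) \cite{MMP17} introduced the eigenvalue $\lambda(2)$ and related it to the dimension of the boundary of the zero set. They also proposed that the size of this boundary governs pathwise uniqueness. The identity $\Lambda(G)=a-\frac12$ and the two-step proof of Lemma \ref{sharp} extend their arguments to stable branching. The martingale in Section 4 is modelled on the conditional mean of the boundary local time of Hughes \cite{Hu}.

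Lemma \ref{onestep} is a version for jump noise of the short-time linear comparison of Li, Xiong and Yang \cite{LXY}. Li and Sun \cite{LS} use $\lambda(2)$ to find regions of low density, where they make perturbations that preserve the law. Our proof of Theorem \ref{T3} shares this idea. Their proof is a direct construction based on Girsanov drifts and an entropy estimate, whereas ours rests on two renormalization inequalities. The use of resampling comes from the theory of noise sensitivity \cite{BKS,Ts}.

Section 2 collects properties of weak solutions. Sections 3, 4 and 5 prove the three theorems in turn. The Appendix constructs the flow.

\medskip\noindent{\bf Notation.} We write $\|\cdot\|$ for the total variation norm, $p_t$ and $P_t$ for the heat kernel and semigroup, and $w(y)=e^{-|y|}$. Under $\E_x$, $B$ is a Brownian motion started at $x$. Densities in stochastic integrands are predictable versions. The positive constants $c,C$ may change between occurrences.

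\section{Properties of the weak solution}

For $1\le q<\alpha$ and predictable $f$,
\begin{equation}\label{stable}
\E\sup_{t\le T}\Big|\int_0^t\!\!\int f\,dL\Big|^q\le C\Big(\E\int_0^T\!\!\int|f|^\alpha dx\,ds\Big)^{q/\alpha}.
\end{equation}
To see this, write the expectation on the right as $K^\alpha$. Estimate the jumps with $z|f|\le K$ in $L^2$ and the others in $L^q$. The same proof applies if only the atoms in a given set of $(z,x)$ are kept.

For bounded Borel $\phi\ge0$ let $v_t\phi$ solve $\partial_tv=\frac12v''-v^\alpha$ with $v_0=\phi$. The map $\phi\mapsto v_t\phi$ is increasing, concave and subadditive, and $v_t\phi\le\bar v_t:=(a/t)^a$. Since $v_t\phi\le P_t\phi$, the Feynman--Kac formula gives
\begin{equation}\label{vlow}
v_t\phi\ge\exp\big(-Ck^{\alpha-1}t^{(3-\alpha)/2}\big)P_t\phi\qquad\text{if }\textstyle\int\phi\le k .
\end{equation}

We use the following standard facts; see \cite{M02,MP03,YZ,Li}. Every solution is a super-Brownian motion in its filtration. That is, for finite stopping times $\tau$,
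\[
\E[e^{-\<X_{\tau+t},\phi\>}\mid\F_\tau]=e^{-\<X_\tau,v_t\phi\>}.
\]
Hence $\E X_t=P_t\mu$, the total mass is a martingale, and $\P(X_t=0)=e^{-\|\mu\|\bar v_t}$. For each $t>0$ the measure $X_t$ almost surely has a density, and for almost every $x$,
\[
X_t(x)=P_t\mu(x)+\int_0^t\!\!\int p_{t-s}(x-y)X_{s-}(y)^\beta L(ds,dy).
\]
By \eqref{stable}, for $0<\theta\le t$ and $1\le q<\alpha$,
\begin{equation}\label{mom}
\E|X_t(x)-P_\theta X_{t-\theta}(x)|^q\le C\big(\theta^{(3-\alpha)/2}P_t\mu(x)\big)^{q/\alpha}.
\end{equation}
Use this with $q=1$ on a large interval, and the bound $2P_t\mu(x)$ outside it. We get
\begin{equation}\label{modulus}
\lim_{\theta\to0}\ \sup_{\theta\le t\le T}\E\|X_t-P_\theta X_{t-\theta}\|=0 .
\end{equation}

The measure $X_t$ is the sum of a Poisson process of nonzero clusters with finite intensity $\bar v_t\int\mu(dx)\mathcal R_t(x,\cdot)$, where
\[
\int e^{-\<\xi,\phi\>}\mathcal R_t(x,d\xi)=1-v_t\phi(x)/\bar v_t .
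\]
The mass of a cluster is $t^a$ times a variable whose law is fixed and has infinite variance, hence unbounded support. So for $\frac18\le t\le1$,
\begin{equation}\label{cluster}
\P(\|X_t\|\ge1)\ge c(\|\mu\|\wedge1),\qquad \E[\|X_t\|;\|X_t\|\ge1]\ge c\|\mu\| .
\end{equation}
Finally, the equation is invariant under translations and under the scaling
\begin{equation}\label{scale}
X_t(A)\longmapsto r^{-2a}X_{r^2t}(rA).
\end{equation}
The corresponding map on the atoms of $N$ is $(s,z,x)\mapsto(s/r^2,z/r^{3/\alpha},x/r)$. It preserves the intensity and does not depend on the solution.

The next estimate is of a classical type; compare \cite{DIP}.

\begin{lemma}\label{speed}
If $\phi$ vanishes on $(y-R,y+R)$, then $v_t\phi(y)\le CR^{-2a}e^{-R^2/(8t)}$. Moreover:

(i) if an open set $O$ is at distance at least $R$ from the support of $\mu$, then
\[
\P(X_s(O)>0\text{ for some }s\le t)\le C\|\mu\|R^{-2a}e^{-R^2/(16t)};
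\]

(ii) for $0<T_0\le t\le1$, $\ \P(X_t([x-1,x+1])>0)\le C_{T_0}\<\mu,w(\cdot-x)\>$.
\end{lemma}

\begin{proof}
The function $\xi\mapsto(2a^2+a)^a[(R-\xi)^{-2a}+(R+\xi)^{-2a}]$ is a stationary supersolution on $(-R,R)$ that is infinite at the endpoints. So $v_s\phi\le CR^{-2a}$ within distance $R/2$ of $y$, for all $s$. As $v$ is a subsolution of the heat equation, $v_t\phi(y)\le CR^{-2a}\P_0(\sup_{s\le t}|B_s|\ge R/2)$. This proves the first claim. Together with $v_t\phi\le\bar v_t$ it gives (ii), on taking $\phi=n1_{[x-1,x+1]}$ and $n\to\infty$.

The same comparison applies to $\partial_tv=\frac12v''-v^\alpha+n1_O$, $v_0=0$, which gives the Laplace transform of the occupation time of $O$. Letting $n\to\infty$ bounds $\P(\int_0^{2t}X_s(O)ds>0)$. Then (i) follows from right continuity.
\end{proof}

For bounded Borel $\phi,\psi\ge0$ and $\kappa\in\{1,\alpha\}$, let $h^\kappa$ solve
\[
\partial_th=\tfrac12h''-\kappa(v_t\phi)^{\alpha-1}h,\qquad h_0=\psi .
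\]
By the Feynman--Kac formula and time reversal,
\begin{equation}\label{rev}
\int h_t^\kappa\,dy=\int\psi(x)\,\Pi^\kappa_t(x)\,dx,\qquad \Pi^\kappa_t(x):=\E_x\exp\Big(-\kappa\int_0^t(v_s\phi)^{\alpha-1}(B_s)\,ds\Big).
\end{equation}

\begin{lemma}\label{FK}
(i) $\E[\<X_t,\psi\>e^{-\<X_t,\phi\>}]=\<\mu,h^\alpha_t\>e^{-\<\mu,v_t\phi\>}$.

(ii) If $X\le Y$ are solutions from $\mu\le\nu$ with the same noise, then
\[
\E[\<Y_t-X_t,\psi\>e^{-\<X_t,\phi\>}]\ge\<\nu-\mu,h^1_t\>e^{-\<\mu,v_t\phi\>}.
\]
\end{lemma}

\begin{proof}
For (i), differentiate the Laplace functional in the direction $\psi$.

For (ii) we may assume by approximation that $\phi,\psi$ are smooth. Write $v=v_{t-s}\phi$ and $h=h^1_{t-s}$. We have $\int z(1-e^{-uz})m(dz)=\alpha u^{\alpha-1}$. So by It\^o's formula the process $\<Y_s-X_s,h\>e^{-\<X_s,v\>}$ has drift
\[
e^{-\<X_s,v\>}\int\big[(Y_s-X_s)-\alpha X_s^{1-\beta}(Y_s^\beta-X_s^\beta)\big]v^{\alpha-1}h\,dy .
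\]
The bracket is nonnegative by concavity of $x^\beta$. The process is dominated by $C\sup_{s\le t}\|Y_s\|$, which is integrable. Hence it is a submartingale.
\end{proof}

\begin{proposition}\label{flow}
Suppose that pathwise uniqueness holds from one nonzero measure. Then it holds from every measure, and the solution is given by a jointly measurable adapted map $\Phi(\mu,N)$. The following hold almost surely for given initial measures.

(i) $\Phi(\mu,N)\le\Phi(\nu,N)$ if $\mu\le\nu$. For all $\mu,\nu$ we have $\E\|\Phi_t(\mu,N)-\Phi_t(\nu,N)\|\le\|\mu-\nu\|$.

(ii) Let $O$ be open. The event that $\Phi(\mu,N)$ does not charge $O$ during $[0,t]$, and the path up to time $t$ on this event, are functions of the noise in $(0,t]\times O^c$.

(iii) Let $I$ be a closed interval. On the event that during $[0,t]$ the solution $\Phi(\mu_1,N)$ is carried by $I$ and $\Phi(\mu_2,N)$ does not charge the interior of $I$, we have $\Phi(\mu_1+\mu_2,N)=\Phi(\mu_1,N)+\Phi(\mu_2,N)$ on $[0,t]$.
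\end{proposition}

We prove this proposition in the Appendix.

\section{Proof of Theorem \ref{T1}}

\subsection{The proof}

Put $g=G/a$ and $g_0=g(0)$.

\medskip\noindent{\bf Step 1: explicit eigenfunctions.} Evaluating \eqref{ode} at a maximum of $F$ gives $g\le1$. Also $g_0<1$, since otherwise $F$ would be constant. We can write \eqref{ode} as
\[
(e^{y^2/2}F')'=-2a(1-g)e^{y^2/2}F .
\]
So $F'<0$ on $(0,\infty)$, and $e^{y^2/2}F'$ grows at most polynomially. The functions
\[
f_*=e^{y^2/2}F,\qquad f_1=e^{y^2/2}F',\qquad f_2=e^{y^2/2}(2aF+yF')
\]
thus belong to $L^2(\gamma)$. They satisfy
\begin{equation}\label{eig}
(-\mathcal A+G)f_*=(a-\tfrac12)f_*,\quad(-\mathcal A+\alpha G)f_1=af_1,\quad(-\mathcal A+\alpha G)f_2=(a+\tfrac12)f_2 .
\end{equation}
The first identity is \eqref{ode}. The other two say that $\partial_xW$ and $\partial_tW$ solve the equation linearized at $W$.

The operators $-\mathcal A+\cV$ have compact resolvent, and their lowest eigenvalue is simple with a positive eigenfunction. Since $f_*>0$ and $f_1$ is odd,
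\begin{equation}\label{bounds}
\Lambda(G)=a-\tfrac12<\lambda<a .
\end{equation}
In particular $\lambda(2)<1$. We write $f_0>0$ for the ground state of $-\mathcal A+\alpha G$.

\medskip\noindent{\bf Step 2: monotonicity and continuity.} In this step a subscript shows the value of $a$. The function $g_a$ solves
\[
\tfrac12g''+\tfrac{a-1}2\,g'^2/g+\tfrac y2g'+g-g^2=0 .
\]
For $b>a$ it follows that $\tilde F=(bg_a)^b$ satisfies $\frac12\tilde F''+\frac y2\tilde F'+b\tilde F\ge\tilde F^{1+1/b}$. The ratio $\tilde F/F_b$ tends to zero at infinity. At its maximum we have $\tilde F'/\tilde F=F_b'/F_b$ and $\tilde F''/\tilde F\le F_b''/F_b$, which gives $\tilde F\le F_b$ there. Hence $g_a\le g_b$ everywhere. The potential $\alpha G=(a+1)g_a$ is therefore strictly increasing in $a$, and so is $\lambda$.

If $a_n\to a$ monotonically, then $g_{a_n}$ converges monotonically, eventually between $g_1$ and $g_{a+1}$. The limit gives a positive even solution of \eqref{ode} with Gaussian decay, so it equals $g_a$. The convergence is uniform by Dini's theorem. Thus $\lambda$ is continuous.

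\medskip\noindent{\bf Step 3: the shape of $F$.} Let $s=y^2$ and $\varphi(s)=-F'(y)/(yF(y))$, a smooth positive function of $s\ge0$. Dots denote derivatives in $s$. Then $\varphi(0)=2a(1-g_0)$ and
\[
\dot g=-\varphi g/(2a),\qquad 2s\dot\varphi=s\varphi^2-s\varphi-\varphi+2a(1-g).
\]
Differentiating gives $2s\ddot\varphi+(3+s-2s\varphi)\dot\varphi=\varphi S$, where $S=\varphi+g-1$. With $K(s)=s^{3/2}\exp\int_0^s(\frac12-\varphi)$, this reads
\[
\frac d{ds}(K\dot\varphi)=\frac{K\varphi S}{2s}.
\]

We claim that $\dot\varphi\ge0$. Suppose not. Since $K\dot\varphi$ vanishes at $0$, there is $s_1$ at which $K\dot\varphi$ and its derivative are both negative. Thus $\dot\varphi<0$ and $S<0$ at $s_1$. While these two inequalities hold, both $K\dot\varphi$ and $S$ decrease, so they hold on all of $[s_1,\infty)$. Then $\varphi\le\varphi(s_1)<1$ there, and $F(y)\ge ce^{-\varphi(s_1)y^2/2}$. This contradicts the asymptotics of $F$, and proves the claim.

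Integrating the equation for $\dot g$ now gives
\begin{equation}\label{shape}
g_0e^{-s\varphi(s)/(2a)}\le g\le g_0e^{-(1-g_0)s}.
\end{equation}

\medskip\noindent{\bf Step 4: the lower bound on $\alpha_c$.} Let $\pi$ be the probability measure proportional to $f_0f_*\,d\gamma$. Pair the first identity of \eqref{eig} with $f_0$, and use that $f_0$ is orthogonal to $f_2=(2a-s\varphi)f_*$. This gives
\[
\lambda=a-\tfrac12+\pi(g),\qquad\pi(s\varphi)=2a .
\]
By \eqref{shape} and Jensen's inequality, $\lambda\ge a-\frac12+g_0/e$.

Take $a=\sqrt{3/2}$. If $g_0\le\frac34$, then $g\le\frac34e^{-y^2/4}$ by \eqref{shape}. The test function $e^{y^2/12}$ would then give
\[
a-\frac12=\Lambda(ag)\le\frac1{48}+\frac{3a}{2\sqrt7},
\]
and so $a<1.21$, which is false. Hence $g_0>\frac34$, and
\[
\lambda>\sqrt{3/2}-\tfrac12+\tfrac3{4e}>1.2247-0.5+0.2759>1 .
\]
This value of $a$ corresponds to $\alpha=1+\sqrt{2/3}$. With Steps 1 and 2, the theorem follows. \qed

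\subsection{The eigenvalue as a decay rate}

The process $e^{-u/2}B_{e^u}$ has generator $\mathcal A$. For $|x|\le1$, the density of $B_1$ under $\P_x$ with respect to $\gamma$ is bounded in $L^2(\gamma)$, and it is at least $e^{-|y|-1/2}$. So the spectral theorem and Brownian scaling give
\begin{equation}\label{OU}
c\Big(\frac t{t_0}\Big)^{-\Lambda(\cV)}\le\E_x\exp\Big(-\int_{t_0}^t\cV\Big(\frac{B_s}{\sqrt s}\Big)\frac{ds}s\Big)\le C\Big(\frac t{t_0}\Big)^{-\Lambda(\cV)},\qquad x^2\le t_0\le t .
\end{equation}

We also use a case of the uniqueness theorem of Marcus and V\'eron \cite{MV}. It states that $W$ is the only nonnegative classical solution of $\partial_tv=\frac12v''-v^\alpha$ on $(0,\infty)\times\R$ which, as $t\downarrow0$, tends to zero locally uniformly off the origin and satisfies $\int_{-1}^1v_t\to\infty$.

\begin{lemma}\label{VSS}
For each $\eta>0$ there is $K$ with the following property. If $\phi$ is supported in $[-R,R]$ and $s\ge KR^2$, then $s(v_s\phi)^{\alpha-1}(y)\le G(y/\sqrt s)+\eta$ for all $y$. If also $s^{a-1/2}\int\phi\ge K$, then $s(v_s\phi)^{\alpha-1}(y)\ge G(y/\sqrt s)-\eta$ for all $y$.
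\end{lemma}

\begin{proof}
By scaling and monotonicity it suffices to show that $v_1\phi_n\to F$ uniformly whenever the supports of $\phi_n$ shrink to $\{0\}$ and $\int\phi_n\to\infty$. By the bound $\bar v_t$ and parabolic regularity, every subsequence has a further subsequence converging locally uniformly to a solution. By Lemma \ref{speed}, the limit vanishes initially off the origin, and the convergence at time $1$ is uniform. Apply \eqref{vlow} to $k\phi_n/\int\phi_n$ for each $k$. It shows that the integral of the limit over $[-1,1]$ tends to infinity as $t\downarrow0$. So the limit is $W$.
\end{proof}

\begin{lemma}\label{sharp}
For $\theta>0$, $t\ge1$ and any solution from $\mu$,
\[
\int\E\big[\<X_t,w(\cdot-x)\>e^{-\theta X_t([x,x+1])}\big]dx\le C_\theta\|\mu\|t^{-\lambda}.
\]
\end{lemma}

\begin{proof}
Take $\phi=\theta1_{[0,1]}$, $\psi=w$ and $h=h^\alpha$. By Lemma \ref{FK}(i) it suffices to show $\int h_t\le Ct^{-\lambda}$. Apply Lemma \ref{VSS} and \eqref{OU}, with $t_0$ the maximum of $x^2$ and a large constant. For each small $\eta>0$ we get
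\begin{equation}\label{rough}
\Pi^\alpha_t(x)\le C(1+x^2)^\lambda t^{-\lambda+\eta}.
\end{equation}
By \eqref{rev} and $h_t\le P_{t/2}h_{t/2}$, it follows that $\sup h_t\le Ct^{-1/2-\lambda+\eta}$.

By convexity of $v^\alpha$, the function $W_{t+1}-v_t\phi$ is a subsolution of the equation for $h$. Initially it is at most $F\le Cw$, so it is at most $Ch_t$. Also $|W_t-W_{t+1}|\le Ct^{-a-1}$. Since $\lambda>a-\frac12$, there is therefore $\eta'>0$ such that
\[
s(v_s\phi)^{\alpha-1}(y)\ge G(y/\sqrt s)-Cs^{-\eta'},\qquad s\ge1 .
\]
The error is integrable against $ds/s$. Using \eqref{OU} again gives \eqref{rough} with $\eta=0$, and \eqref{rev} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\subsection{The proof}

A \emph{pair} means two solutions $X,Y$ with the same noise, from deterministic measures $\mu,\nu$. For a pair put
\[
U=Y-X,\qquad V=Y^\beta-X^\beta,\qquad Q=V1_{\{X\vee Y<1\}},
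\]
and define
\[
\xi(y)=\E\int_0^1\!\!\int_y^{y+1}|Q_s(x)|\,dx\,ds,\qquad\Xi(x)=\int e^{-2|x-y|}\xi(y)^{1/10}dy,
\]
\[
\cE(x)=\min\{P_1\mu(x),\,P_1\nu(x),\,\Xi(x)\},\qquad\cE=\cE(0).
\]
The quantities $|Q|,\xi,\Xi,\cE$ are all at most $1$. The first lemma says that $\cE$ bounds the difference created in one unit of time.

\begin{lemma}\label{onestep}
For every pair, $\E\|U_1\|\le\|U_0\|+C\int\cE(x)\,dx$, where $C$ depends only on $\alpha$.
\end{lemma}

Let $\chi_t(y)=t^{-1/2-\lambda}f_0(y/\sqrt t)e^{-y^2/(2t)}$. It solves $\partial_t\chi=\frac12\chi''-\alpha W^{\alpha-1}\chi$. It has Gaussian tails, because $f_0e^{-y^2/4}$ belongs to $H^1(\R)$ and so is bounded. By Lemma \ref{FK}(i),
\[
H^{t,x}_s(X)=\<X_s,\chi_{t-s}(\cdot-x)\>\exp\big(-\<X_s,W_{t-s}(\cdot-x)\>\big),\qquad0\le s<t,
\]
is a nonnegative martingale. The geometric mean of two nonnegative martingales is a supermartingale. So, writing $H=H^{2,0}$, we have for each pair
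\[
\mathcal D:=\sqrt{H_0(X)H_0(Y)}-\E\sqrt{H_1(X)H_1(Y)}\ge0 .
\]
For $0<\eps<1$ let $\cK_\eps=\{\mu:\ P_1\mu(0)\ge\eps,\ \<\mu,w\>\le1/\eps\}$.

\begin{lemma}\label{hell}
For all $\eps,\eta>0$ there is $C_{\eps,\eta}$ such that $\cE\le\eta+C_{\eps,\eta}\mathcal D$ for every pair with $\mu,\nu\in\cK_\eps$.
\end{lemma}

Now fix two solutions $X,Y$ from $\mu_0$ with the same noise. Given $r,\tau>0$ and $x\in\R$, move $(\tau,x)$ to the origin and rescale by \eqref{scale}. Conditionally on $\F_\tau$ the result is a pair. Its quantities $\mu,\nu,\cE,\mathcal D$ are $\F_\tau$-measurable and depend on $x$. For a function $\Theta$ of them put
\[
\M_{r,\tau}[\Theta]=r^{2a-1-2\lambda}\int\E[\Theta]\,dx .
\]

\begin{lemma}\label{tails}
Let $\tau_0>0$. Uniformly in $\tau\ge\tau_0$ and $2r^2\le\tau_0$,
\[
\M_{r,\tau}[1_{\{\mu\in\cK_\eps\}}]\le C_\eps,\qquad\M_{r,\tau}[\cE1_{\{\mu\notin\cK_\eps\}}]\le C\eps^{1/2}.
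\]
The same bounds hold with $\nu$ in place of $\mu$.
\end{lemma}

We first deduce the theorem from the three lemmas.

\begin{proof}[Proof of Theorem \ref{T2}]
Here $\lambda\ge1$. Put $D(t)=\E\|Y_t-X_t\|$. Lemma \ref{onestep} and scaling give
\begin{equation}\label{incr}
D(\tau+r^2)-D(\tau)\le Cr^{2\lambda}\,\M_{r,\tau}[\cE].
\end{equation}

Fix $t>0$. The function
\[
\Gamma(s)=\int\E\sqrt{H^{t,x}_s(X)H^{t,x}_s(Y)}\,dx,\qquad0\le s<t,
\]
is nonnegative and nonincreasing, and $\Gamma(0)\le\|\mu_0\|\int\chi_t<\infty$. By the self-similarity of $\chi$ and $W$,
\[
\M_{r,t-2r^2}[\mathcal D]=\Gamma(t-2r^2)-\Gamma(t-r^2)\longrightarrow0\qquad(r\to0).
\]
Lemmas \ref{hell} and \ref{tails} then give
\[
\limsup_{r\to0}\M_{r,t-2r^2}[\cE]\le C\eps^{1/2}+\eta C_\eps .
\]
Let $\eta\to0$ and then $\eps\to0$. We obtain $\M_{r,t-2r^2}[\cE]\to0$. By Lemma \ref{tails} this quantity is also bounded, for $t$ in a compact subset of $(0,\infty)$ and small $r$.

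Put $\tau=t-2r^2$ in \eqref{incr}, divide by $r^2$, and integrate over $t\in[t_1,t_2]$. Since $\lambda\ge1$, dominated convergence gives $D(t_2)\le D(t_1)$ whenever $0<t_1<t_2$ are Lebesgue points of $D$. By \eqref{modulus} with $\theta=t$, we have $D(0+)=0$. So $D=0$ almost everywhere, and $X=Y$ by right continuity. The remaining assertions follow from Proposition \ref{flow}.
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{onestep}]
By concavity, $V=bU+Q$ with a predictable multiplier $0\le b\le1$. For a set $A$ let $L^A$ be the compensated part of $L$ made of the atoms with $z\in A$. Choose $q\in(\alpha,2)$ so close to $\alpha$ that $q<\alpha^2$ and $\frac{q-1}2+\frac q{2\alpha}<1$. By \eqref{mom}, $\E|V_s(y)|^q\le C_{\mu,\nu}s^{-q/(2\alpha)}$ for $s\le1$.

\medskip\noindent{\bf Step 1: an auxiliary linear equation.} For $0<\delta<1$ and $t\le1$ consider
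\[
Z_t(x)=\int_0^t\!\!\int p_{t-s}(x-y)\big\{(bZ+Q)\,dL^{(\delta,1]}+V\,dL^{(0,\delta]}\big\}.
\]
We have $\E|\int f\,dL^A|^q\le C\int_Az^qm(dz)\,\E\iint|f|^q$. So Picard iteration gives a solution that is bounded in $L^q$. Let $k_t(x)=p_t(x)^q$, and let $*$ denote space-time convolution. Then
\[
\E|Z|^q\le Ck*\big(\E|Z|^q+\E|Q|\big)+C_{\mu,\nu}\delta^{q-\alpha}.
\]
Since $k_t=Ct^{-(q-1)/2}p_{t/q}$, the beta integral shows that $\sum_{n\ge1}(Ck)^{*n}\le C'k$ for $t\le1$. Hence $\E|Z|^q\le Ck*\E|Q|+o(1)$, where $o(1)\to0$ uniformly as $\delta\to0$.

The function $k_t(x)e^{4|x|}$ belongs to $L^{5/4}([0,1]\times\R)$, because $5q/4<3$. So for any $y_0$, H\"older's inequality gives
\[
k*\E|Q|\,(t,x)\le C\Big(\sum_{y\in y_0+\mathbb Z}e^{-20|x-y|}\xi(y)\Big)^{1/5}.
\]
The same holds with $p$ in place of $k$. Take $q$-th roots, use $\xi\le1$, and average over $y_0\in[0,1]$. We obtain
\begin{equation}\label{Zbound}
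\E|Z_t(x)|+p*\E|Q|\,(t,x)\le C\,\Xi(x)+o(1),\qquad t\le1 .
\end{equation}

\medskip\noindent{\bf Step 2: a pathwise comparison.} The difference $S=U-Z$ satisfies
\[
S_t(x)=P_tU_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\big\{bS\,dL^{(\delta,\infty)}+(bZ+Q)\,dL^{(1,\infty)}\big\}.
\]
These integrals are defined path by path. Put $m_\delta=\int_\delta^\infty z\,m(dz)$, and define the signed measure
\[
\Theta(ds,dy)=bS\int_{z>\delta}z\,N(ds,dz,dy)+(bZ+Q)\,L^{(1,\infty)}(ds,dy).
\]
Almost surely, $S$ is the mild solution of $\partial_tS=\frac12S''-m_\delta bS+\Theta$, which is unique in $L^1(w\,dt\,dy)$. The potential $m_\delta b$ is bounded, so this equation has a nonnegative fundamental solution. Therefore $|S|\le\bar S$, where $\bar S$ solves the same equation with data $|U_0|$ and $|\Theta|$. Consequently
\[
|S_t|\le P_t|U_0|-m_\delta\,p*(b|S|)+p*|\Theta| .
\]
The mean measure of $|\Theta|$ has density at most $m_\delta\E[b|S|]+C\,\E|bZ+Q|$. On taking expectations the two terms with $m_\delta$, which are finite, cancel.

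Now use \eqref{Zbound} and $P_t\Xi\le C\Xi$ for $t\le1$, and let $\delta\to0$. This gives $\E|U_1|\le P_1|U_0|+C\Xi$ almost everywhere. We also have the trivial bound
\[
\E|U_1|\le P_1(\mu+\nu)=P_1|U_0|+2P_1(\mu\wedge\nu).
\]
Take the smaller of the two bounds and integrate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hell}]
Since $\cE\le\Xi(0)\le1$, it suffices to prove the following. Along any sequence of pairs with initial measures in $\cK_\eps$ and $\mathcal D\to0$, we have $\xi(y_0)\to0$ for each $y_0$.

For $1\le t\le2$ the functions $\chi_t,W_t$ are at most $Cw$ and are bounded below on compact sets. A measure in $\cK_\eps$ has mass at least $\eps/2$ in an interval that depends only on $\eps$. So $H_0(X)$ and $H_0(Y)$ stay in a compact subset of $(0,\infty)$. The martingales $A=H(X)/H_0(X)$ and $A'=H(Y)/H_0(Y)$ have mean one, and
\[
\E\big(\sqrt{A_1}-\sqrt{A_1'}\big)^2=2\mathcal D/\sqrt{H_0(X)H_0(Y)}\longrightarrow0 .
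\]
Thus $\E|A_1-A_1'|\to0$. By Doob's inequality, $\sup_{s\le1}|A_s-A'_s|\to0$ in probability.

An atom $(s,z,y)$ of $N$ takes $A$ to the value
\[
J(z)=(A_{s-}+\theta uz)e^{-uzW_{2-s}(y)},\qquad u=X_{s-}(y)^\beta,\quad\theta=\frac{\chi_{2-s}(y)e^{-\<X_{s-},W_{2-s}\>}}{H_0(X)} .
\]
Define $J',u',\theta'$ from $Y$ in the same way. For each $\eta'>0$, the probability that some atom with $s\le1$ has $|J-J'|>\eta'$ tends to zero. Stop the count of such atoms at the first one and compensate. We get
\begin{equation}\label{comp}
\int_0^1\!ds\int_{y_0}^{y_0+1}\!dy\int_1^21_{\{|J(z)-J'(z)|>\eta'\}}\,m(dz)\longrightarrow0\quad\text{in probability}.
\end{equation}

Fix $\eta>0$. Apply Doob's inequality to $\<X_s+Y_s,P_{1-s}w\>$. It shows that, with probability at least $1-\eta$, $\<X_s+Y_s,w\>\le C_{\eps,\eta}$ for all $s\le1$. On this event $A_{s-}$ and $A'_{s-}$ are bounded, and for $y\in[y_0,y_0+1]$ the numbers $\theta,\theta',W_{2-s}(y)$ lie in a compact subset of $(0,\infty)$.

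If $u\ne u'$, the analytic functions $J$ and $J'$ are different. Indeed, either they decay at different exponential rates, or exactly one of them is constant. By compactness there is $\eta'>0$ such that, on the above event, $u,u'\le1$ and $|u-u'|\ge\eta$ imply that the inner integral in \eqref{comp} is at least $\eta'$. Hence $\limsup\xi(y_0)\le2\eta$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tails}]
Write $\M=\M_{r,\tau}$. Let $\mu'$ be the rescaled state of $X$ one unit of rescaled time before $\mu$. Apply Lemma \ref{sharp} to the rescaled solution, whose initial mass is $r^{-2a}\|\mu_0\|$, at time $\tau/r^2$. For all $y$ it gives
\begin{equation}\label{basic}
\M\big[\<\mu,w(\cdot-y)\>e^{-\theta\mu([y,y+1])}\big]\le C_\theta .
\end{equation}
The same holds for $\mu'$. For $y=0$ and $\theta=1$ the integrand is bounded below on $\cK_\eps$. This proves the first bound.

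Next consider the event $\{P_1\mu(0)<\eps\}$. On it $\cE\le e\<\mu,p_1\>e^{-\<\mu,p_1\>/\eps}$. Given $\mu'$, the right side has conditional mean
\[
e\<\mu',h\>e^{-\<\mu',v_1(p_1/\eps)\>},\qquad h=\partial_\theta v_1(\theta p_1)\big|_{\theta=1/\eps}.
\]
By concavity, $h\le\min(\eps\bar v_1,p_2)\le C\eps^{1/2}w$. Also $v_1(p_1/\eps)\ge v_1p_1\ge c1_{[0,1]}$. So by \eqref{basic} this event contributes at most $C\eps^{1/2}$.

Finally consider $\{\<\mu,w\>>1/\eps\}$, where we use $\cE\le\Xi(0)$. Put $n_y=\mu'([y,y+1])$ and $M_y=\<\mu',w(\cdot-y)\>$, so that $M_y\ge n_y/e$. Apply \eqref{vlow} to an approximate identity. For a solution $\tilde X$ from $\mu'$, $s\le2$ and almost every $x$, it gives
\[
\P(\tilde X_s(x)<1)\le e\,\E e^{-\tilde X_s(x)}\le e^{1-cP_s\mu'(x)} .
\]
Since $|Q|\le1_{\{X<1\}}$, we get $\E[\xi(y)\mid\mu']\le Ce^{-cn_y}$. By the inequalities of Jensen and Markov,
\[
\E\big[\xi(y)^{1/10};\ \<\mu,w\>>1/\eps\ \big|\ \mu'\big]\le C\min\{e^{-cn_y},\ \eps e^{|y|}M_y\}\le C\eps^{1/2}e^{|y|}M_ye^{-cn_y/2}.
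\]
For the last step use the second term if $n_y\le1$, and the geometric mean of the two terms otherwise. Now apply \eqref{basic} and integrate against $e^{-2|y|}dy$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\subsection{The proof}

Throughout this section $\alpha_c<\alpha<2$. By Theorem \ref{T1},
\begin{equation}\label{range}
\lambda<1,\qquad a^2<3/2 .
\end{equation}
We assume that pathwise uniqueness holds from some nonzero measure, and seek a contradiction. All solutions are given by the flow $\Phi$ of Proposition \ref{flow}.

Let $0<\eta<1/10$. For small $r>0$ put $\rho=r^{1+\eta}$ and $\ell=\rho^{2a}$. Constants in exponents of $r$ depend only on $\alpha$. A quantity is \emph{negligible} if it is $O(r^n)$ for every $n$. For $k\in\mathbb Z$ let
\[
J_k=\{y:|y-6kr|\le r\},\quad I_k=\{y:|y-6kr|\le2r\},\quad M_k=\{y:r<|y-6kr|<3r\}.
\]
We say that a measure $\mu$ has an \emph{island at $k$} if
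\[
\|\mu\|\le\tfrac12,\qquad\mu(J_k)\le\ell,\qquad\mu(M_k)=0 .
\]
In that case let $X^{\rm in}$ and $X^{\rm out}$ be the solutions from $\mu|_{J_k}$ and $\mu|_{J_k^c}$. Call a solution \emph{confined} if it is carried by $I_k$ during $[0,\rho^2]$. Let $O$ be the event that $X^{\rm out}$ does not charge the interior of $I_k$ during $[0,\rho^2]$ and that $\|X^{\rm out}_{\rho^2}\|\le1$. Lemma \ref{speed}(i), Markov's inequality and Proposition \ref{flow} give three facts for small $r$.
\begin{itemize}
\item[(L1)] A solution started on $J_k$ with mass at most $2$ is confined, except on an event of negligible probability. Also $\P(O)\ge2/5$.
\item[(L2)] Confinement, and the path when confined, depend only on the noise in $I_k$. The event $O$, and $X^{\rm out}$ on $O$, depend only on the noise outside $I_k$.
\item[(L3)] If $O$ occurs and $X^{\rm in}$ is confined, then $\Phi(\mu,N)=X^{\rm in}+X^{\rm out}$ on $[0,\rho^2]$.
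\end{itemize}
By Lemma \ref{speed}(ii) we also have
\begin{equation}\label{occupied}
\sum_k\P(X_t(J_k)>0)\le C_{T_0}\|X_0\|/r,\qquad T_0\le t\le1 .
\end{equation}

The first lemma says that there are many islands. The second says that small differences are amplified at almost the largest rate allowed for a martingale.

\begin{lemma}\label{islands}
There is $C_1=C_1(\alpha)$ with the following property. Fix $\eta$ and $T_0>0$. For all small $r$, all $t\in[T_0,1]$, and all solutions $X\le Y$ with the same noise from $\mu\le\nu$ with $\|\mu\|\le1$,
\begin{align*}
\sum_k\E[X_t(J_k);\ X_t\text{ has an island at }k]&\ge\|\mu\|\,r^{2\lambda+C_1\eta},\\
\sum_k\E[(Y_t-X_t)(J_k);\ X_t\text{ has an island at }k]&\ge\|\nu-\mu\|\,r^{2a-1+C_1\eta}.
\end{align*}
\end{lemma}

\begin{lemma}\label{amp}
For each $p>1$ there is $c>0$ with the following property. If $\mu\le\nu$, $\|\mu\|\le1$ and $\|\nu-\mu\|\ge\delta$ for some $\delta\in(0,1]$, then the solutions from $\mu,\nu$ with the same noise satisfy
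\[
\P(X_t=0,\ \|Y_t\|\ge1)\ge c\,\delta^p,\qquad\tfrac14\le t\le1 .
\]
\end{lemma}

For $0<\eps<1$ let $N_0,N_1,N_2,N_3$ be independent Poisson measures. The intensity of $N_0$ is $1-\eps$ times that of $N$, and the intensity of each of the others is $\eps$ times that of $N$. Put $X=\Phi(\mu,N_0+N_1)$, $X'=\Phi(\mu,N_0+N_2)$ and
\[
u(\eps)=\inf_{0<\|\mu\|\le1}\ \|\mu\|^{-1}\,\P(X_1=0,\ \|X_1'\|\ge1).
\]

\begin{lemma}\label{soft}
(i) Let $Y,Y'$ be solutions in one filtration, possibly with different noises. If $\|Y_0\|\le K$ and $\|Y_0'\|\ge\|Y_0\|+\frac12$, then $\P(Y_t=0,\|Y'_t\|\ge1)\ge c_K$ for $\frac14\le t\le1$.

(ii) We have $u(\eps)>0$ for every $\eps$, and $u(\eps)\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $\eta$ so small that
\begin{equation}\label{eta}
C_1\eta+2a\eta(1+\eta)\le1-\lambda .
\end{equation}
Write $u=u(\eps)$ and take $r=u^{1/6}$. By Lemma \ref{soft}(ii), $r$ is positive and tends to zero with $\eps$. Fix $\mu$ with $0<\|\mu\|\le1$. The constants below do not depend on $\mu$ or $\eps$.

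\medskip\noindent{\bf Step 1: marked boxes.} Let $t_j=\frac14+j\rho^2$, and consider the boxes $\sB=(t_j,t_{j+1}]\times I_k$ with $j\ge0$ and $t_{j+1}\le\frac12$. Call $\sB$ \emph{eligible} if $X_{t_j}$ has an island at $k$ and $X_{t_j}(J_k)\ge r^4$. Only finitely many boxes are eligible. Put
\[
q_\sB=u\,X_{t_j}(J_k)/\ell\quad\text{if $\sB$ is eligible},\qquad q_\sB=0\quad\text{otherwise}.
\]
By \eqref{range}, $\rho^2\ell\ge r^5$. By \eqref{occupied}, islands of mass below $r^4$ contribute at most $Cr^3\|\mu\|$ to the first sum in Lemma \ref{islands}. Therefore
\begin{equation}\label{qsum}
\sum_\sB q_\sB\le r\quad\text{a.s.},\qquad\E\sum_\sB q_\sB\ge c\|\mu\|\,u\,\ell^{-1}r^{2\lambda-2+C_1\eta}.
\end{equation}

For an eligible box, start two solutions at time $t_j$ from $X_{t_j}|_{J_k}$, one with noise $N_0+N_1$ and one with noise $N_0+N_2$. Let $E_\sB$ be the event that both are confined and that, at time $t_{j+1}$, one is zero while the other has mass at least $\ell$. Scale by $\rho$ and use the definition of $u$. By (L1), $\P(E_\sB\mid\F_{t_j})$ is at least $2q_\sB$ minus a negligible term. Since $q_\sB\ge r^{10}$, it is at least $q_\sB$.

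Attach an independent uniform variable to each box, revealed at the end of its time interval. Call an eligible box \emph{marked} if $E_\sB$ occurs and its variable is at most $q_\sB/\P(E_\sB\mid\F_{t_j})$. By (L2), given $\F_{t_j}$ the boxes of the $j$-th time interval are marked independently, with probabilities $q_\sB$. Let $\sB^*$ be the first marked box in the lexicographic order of $(j,k)$, if there is one.

\medskip\noindent{\bf Step 2: a swap that preserves the law.} Obtain $\hat N_1$ from $N_1$ by replacing its restriction to $\sB^*$ with that of $N_2$. If no box is marked, put $\hat N_1=N_1$. Let $\hat X=\Phi(\mu,N_0+\hat N_1)$.

For a fixed box $\sB$, exchanging $N_1$ and $N_2$ inside $\sB$ preserves the joint law of all the variables. It does not change the past of $\sB$, the event $E_\sB$, or the other marks in the same time interval. So it preserves $\{\sB^*=\sB\}$. Summing over $\sB$ gives
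\begin{equation}\label{samelaw}
(N_0,\hat N_1)\overset{d}{=}(N_0,N_1).
\end{equation}

\medskip\noindent{\bf Step 3: the effect of the swap.} Let $O_\sB$ be the event $O$ for the island of $\sB$ and the noise $N_0+N_1$. Consider the event $\{\sB^*=\sB\}\cap O_\sB$. By (L2) and (L3), one of the measures $X_{t_{j+1}},\hat X_{t_{j+1}}$ then has mass at most $1$, and the other equals it plus a measure of mass at least $\ell$. After time $t_{j+1}$ the two solutions have the same noise.

Given $\F_{t_j}$, the mark of $\sB$ is independent of $O_\sB$ and the other marks of its time interval. Let $A_j$ be the event that no box of an earlier time interval is marked. By (L1) and \eqref{qsum},
\[
\P(\sB^*=\sB,\ O_\sB\mid\F_{t_j})\ge(\tfrac25-r)\,q_\sB1_{A_j}.
\]
Moreover,
\[
\E\sum_\sB q_\sB1_{A_j^c}\le r\,\P(\text{some box is marked})\le r\,\E\sum_\sB q_\sB .
\]
Hence $\sum_\sB\P(\sB^*=\sB,O_\sB)\ge\frac13\E\sum_\sB q_\sB$.

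Let $E$ be the event that one of $X_{3/4},\hat X_{3/4}$ is zero and the other has mass at least $1$. Apply Lemma \ref{amp} at time $t_{j+1}$, with $p=1+\eta$ and $\delta=\ell$. By \eqref{qsum} and \eqref{eta},
\[
\P(E)\ge c\|\mu\|\,u\,\ell^{\eta}r^{2\lambda-2+C_1\eta}\ge c\|\mu\|\,u\,r^{\lambda-1}.
\]

\medskip\noindent{\bf Step 4: the contradiction.} Call two measures \emph{apart} if the smaller mass is at most $\frac12$ and the masses differ by at least $\frac12$. Let $Y=\Phi(\mu,N_0+N_3)$. On $E$, the measure $Y_{3/4}$ is apart from at least one of $X_{3/4}$ and $\hat X_{3/4}$. By \eqref{samelaw}, both $(X,Y)$ and $(\hat X,Y)$ have the law of $(X,X')$. So $X_{3/4}$ and $X'_{3/4}$ are apart with probability at least $\frac12\P(E)$. By symmetry and Lemma \ref{soft}(i),
\[
\P(X_1=0,\ \|X_1'\|\ge1)\ge c\|\mu\|\,u\,r^{\lambda-1}.
\]
Taking the infimum over $\mu$ gives $u\ge cur^{\lambda-1}$. Since $u>0$ and $\lambda<1$, this is false for small $\eps$.
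\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{islands}]
We treat the two cases together. Let $(Z,\kappa)$ be $(X,\alpha)$ or $(Y-X,1)$. By \eqref{bounds}, the claimed lower bound is $\|Z_0\|r^{2\Lambda(\kappa G)+C_1\eta}$ in both cases. Put $\rho_1=r^{1+2\eta}$ and
\[
\psi=1_{J_0},\qquad\phi_1=n1_{M_0}+\rho_1^{-2a}1_{J_0},\qquad\phi=\phi_1+r^{-\eta}.
\]
If $X_t$ has no island at $k$, then $\lim_{n\to\infty}e^{-\<X_t,\phi(\cdot-6kr)\>}\le e^{-r^{-\eta}/2}$. So these events contribute at most $\|Z_0\|e^{-r^{-\eta}/2}$ in total. It therefore suffices to bound
\[
\Sigma=\sum_k\E\big[Z_t(J_k)e^{-\<X_t,\phi(\cdot-6kr)\>}\big]
\]
from below, uniformly in $n$.

We have $(v_s\phi)^{\alpha-1}\le a/s$, so $h^\kappa_t\ge cP_{t/2}h^\kappa_{t/2}$. Also $\sum_kp_{t/2}(y-6kr)\ge c/r$ for all $y$. By Lemma \ref{FK} and \eqref{rev},
\[
\Sigma\ge c\|Z_0\|\,r^{-1}\int h^\kappa_{t/2}\ge c\|Z_0\|\inf_{|x|\le r/4}\Pi^\kappa_{t/2}(x).
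\]
By subadditivity, $(v_s\phi)^{\alpha-1}\le(v_s\phi_1)^{\alpha-1}+(r^{\eta/a}+s/a)^{-1}$. The integral of the last term over $[0,1]$ is at most $C+\eta\log(1/r)$. For the term with $\phi_1$ we use three time ranges.
\begin{itemize}
\item For $s\le\rho_1^2$, the path $B$ stays in $[-r/2,r/2]$ except with negligible probability. There $v_s\phi_1\le\rho_1^{-2a}+Cr^{-2a}$ by Lemma \ref{speed}. So this range contributes at most $C$ to the integral.
\item For $\rho_1^2\le s\le9Kr^2$, with $K$ from Lemma \ref{VSS}, the bound $a/s$ gives a contribution of at most $C+4a\eta\log(1/r)$.
\item For $s\ge9Kr^2$, Lemma \ref{VSS} bounds the integrand by $(G(B_s/\sqrt s)+\eta)/s$.
\end{itemize}
Now \eqref{OU} gives $\Pi^\kappa_{t/2}(x)\ge r^{2\Lambda(\kappa G)+C\eta}$ for small $r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{amp}]
For $\mu\le\nu$ put $U=Y-X$, $\delta=\|\nu-\mu\|$ and
\[
\Omega_T=\E[\|Y_T\|;\ X_T=0].
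\]
This is nondecreasing in $T$. We say that $(A_p)$ holds if, for every $T\in(0,1]$, there is $c>0$ such that
\[
\Omega_T\ge c\,\delta(\delta\wedge1)^{p-1}\qquad\text{whenever }\|\mu\|\le1 .
\]

\medskip\noindent{\bf Step 1: $(A_a)$ holds.} Let $\zeta\le\zeta'$ be the extinction times of $X$ and $Y$. Then
\[
\E[\zeta'\wedge T-\zeta\wedge T]=\int_0^T\big(e^{-\|\mu\|\bar v_t}-e^{-\|\nu\|\bar v_t}\big)dt\ge c(\delta\wedge1).
\]
Since $a>1$, we also have $\E[\zeta'-\zeta\mid\F_\zeta]=C\|Y_\zeta\|^{1/a}$ with $C<\infty$. So the left side is at most $C\,\E[\|Y_\zeta\|^{1/a};\zeta\le T]\le C\Omega_T^{1/a}$. This proves the claim for bounded $\delta$. For large $\delta$,
\[
\Omega_T\ge\tfrac\delta2\big[\P(X_T=0)-\P(\|Y_T\|<\tfrac\delta2)\big]\ge c\,\delta,
\]
because the second probability tends to zero by \eqref{stable}.

\medskip\noindent{\bf Step 2: improving the exponent.} Assume $(A_p)$ for some $p\in(1,a]$. We prove $(A_{p'})$ for every
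\begin{equation}\label{improve}
p'>1+(p-1)(ap-\tfrac12).
\end{equation}
Only small $\delta$ needs attention. Fix $T$ and $\eta$, and put
\[
r=\delta^{(p-1)/2},\qquad\varpi=\delta r^{2a-1+C_1\eta},\qquad t_j=T/4+j\rho^2\le T/2 .
\]
Let $\tau$ be the first $t_j$ at which $\|U_{t_j}\|\ge\ell$ and $\|X_{t_j}\|\le1$, with $\tau=\infty$ if there is none. Put $S=\E[\|U_\tau\|;\tau<\infty]$. Applying $(A_p)$ at time $\tau$ gives
\begin{equation}\label{OmS}
\Omega_T\ge c\,\ell^{p-1}S .
\end{equation}

Let $d_{jk}=U_{t_j}(J_k)$. Call $(j,k)$ \emph{good} if $X_{t_j}$ has an island at $k$ and $d_{jk}\ge\varpi r^{1+\eta}$. By Lemma \ref{islands}, and \eqref{occupied} applied to $Y$, we have $\E\sum_{k\text{ good}}d_{jk}\ge\varpi/2$. Since $\|U\|$ is a martingale, $\E[\|U_{t_j}\|;\tau\le t_j]\le S$. Hence
\begin{equation}\label{goodmass}
\E\Big[\sum_{k\text{ good}}d_{jk};\ \tau>t_j\Big]\ge(\varpi/2-S)^+ .
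\end{equation}

Condition on $\F_{t_j}$, and suppose that $\tau>t_j$ and $(j,k)$ is good. Then $d_{jk}<\ell$, because $\|X_{t_j}\|\le\frac12$. Let $X^{\rm in}\le Y^{\rm in}$ start at time $t_j$ from the restrictions of $X_{t_j},Y_{t_j}$ to $J_k$. Scale by $\rho$, use $(A_p)$ for half a unit of time, and use \eqref{cluster} for the other half. We get
\[
\E\big[\|Y^{\rm in}_{t_{j+1}}\|;\ X^{\rm in}_{t_{j+1}}=0,\ \|Y^{\rm in}_{t_{j+1}}\|\ge\ell\ \big|\ \F_{t_j}\big]\ge c\,d_{jk}(d_{jk}/\ell)^{p-1}\ge c\,r^{2+C\eta}d_{jk}.
\]
The last step uses $d_{jk}/\ell\ge\delta r^{C_1\eta}$ and $\delta^{p-1}=r^2$. The right side is at least a fixed power of $r$. By (L1) and H\"older's inequality, we may therefore add the requirement that $Y^{\rm in}$, and hence $X^{\rm in}$, is confined.

Suppose that the event $O$ for this island also occurs. It is independent of the previous requirements by (L2). Then (L3) gives $\|X_{t_{j+1}}\|\le1$ and $X_{t_{j+1}}(I_k)=0$. Since $Y\ge Y^{\rm in}$, we obtain
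\[
\E\big[U_{t_{j+1}}(I_k);\ U_{t_{j+1}}(I_k)\ge\ell,\ \|X_{t_{j+1}}\|\le1\ \big|\ \F_{t_j}\big]\ge c\,r^{2+C\eta}d_{jk}.
\]
On the event in this expectation, $\tau=t_{j+1}$. The intervals $I_k$ are disjoint, and there are at least $cr^{-2}$ values of $j$. Summing over $k$ and $j$ and using \eqref{goodmass} gives
\[
S\ge c\,r^{C\eta}(\varpi/2-S)^+ .
\]
Thus $S\ge c\,r^{C\eta}\varpi$. By \eqref{OmS}, $\Omega_T\ge c\,\delta r^{2ap-1+C\eta}$. Since $r=\delta^{(p-1)/2}$ and $\eta$ is arbitrary, this proves $(A_{p'})$ in the range \eqref{improve}.

By \eqref{range}, $ap-\frac12\le a^2-\frac12<1$. Iterating from Step 1, we conclude that $(A_p)$ holds for every $p>1$.

\medskip\noindent{\bf Step 3: from means to probabilities.} By monotonicity we may assume $\|\nu-\mu\|=\delta\le1$. Take $T=\frac18$ and $q\in(1,\alpha)$. The moment $\E\|X_T\|^q$ is a finite function of $\|X_0\|$, and it is convex by the branching property. So it is Lipschitz on $[0,2]$, and
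\[
\E[\|Y_T\|;\ X_T=0,\ \|Y_T\|>K]\le K^{1-q}\,\E\big[\|Y_T\|^q-\|X_T\|^q\big]\le CK^{1-q}\delta .
\]
Choose $K=C'\delta^{-(p-1)/(q-1)}$ with $C'$ large. Then $(A_p)$ gives
\[
\E[\|Y_T\|\wedge1;\ X_T=0]\ge c\,\delta^{p+(p-1)/(q-1)}.
\]
Apply \eqref{cluster} on $[T,t]$. The exponent tends to $1$ as $p\downarrow1$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{soft}]
(i) Put $x=\|Y_0\|$. For constants $\theta,\delta>0$,
\[
\P(Y_{1/8}=0,\ \|Y'_{1/8}\|\ge\delta)\ge e^{-x\bar v_{1/8}}-e^{\theta\delta}e^{-(x+1/2)v_{1/8}\theta}.
\]
Since $v_{1/8}\theta\uparrow\bar v_{1/8}$ as $\theta\to\infty$, we can take $\theta$ large and then $\delta$ small to make the right side positive, uniformly in $x\le K$. Now use \eqref{cluster}.

(ii) Let $\tau$ be the first time at which $\|X\|$ and $\|X'\|$ differ by at least $1$. The atoms of $N_2$ cause jumps of $\|X'\|$ of size at least $2$ at rate $c\eps\|X'_s\|$. Such a jump cannot occur strictly before $\tau$. Hence
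\[
\P(\tau\le\tfrac12)\ge c\eps\int_{1/4}^{1/2}\big[\P(\|X_s'\|\ge1)-\P(\tau\le\tfrac12)\big]ds .
\]
By \eqref{cluster}, $\P(\tau\le\frac12)\ge c\eps\|\mu\|$. Also $\P(\sup_s\|X_s\|>K)\le\|\mu\|/K$. Take $K$ to be a large multiple of $1/\eps$, and apply (i) at time $\tau$, using the symmetry of $(X,X')$. This gives $u(\eps)>0$.

For the limit, fix $\mu$ and let $f(N)=1_{\{\Phi_1(\mu,N)=0\}}$. Let $f_n$ be its projection on the $n$-th Poisson chaos. By Mehler's formula,
\[
\P(X_1=0,\ X_1'\ne0)=\sum_{n\ge1}\big(1-(1-\eps)^n\big)\E f_n^2\longrightarrow0\qquad(\eps\to0).\qedhere
\]
\end{proof}

\section{Appendix: proof of Proposition \ref{flow}}

We need a version for stable branching of an absolute continuity result of Evans and Perkins \cite{EP}.

\begin{lemma}\label{equiv}
For fixed $t>0$, the laws of $X_t$ from any two nonzero initial measures are equivalent.
\end{lemma}

\begin{proof}
Let $q_t=1-v_t\phi/\bar v_t$ be the Laplace functional of the cluster law. A direct computation gives
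\[
\partial_t(tq_t)=\tfrac12(tq_t)''+f(q_t),\qquad f(q)=a\big[(1-q)^\alpha-1+\alpha q\big].
\]
The function $f$ is a probability generating function. So $f(q_s(y))$ is the Laplace functional of a law $\tilde{\mathcal R}_s(y,\cdot)$, and
\[
\mathcal R_t(x,\cdot)=\frac1t\int_0^t\!\!\int p_{t-s}(x-y)\,\tilde{\mathcal R}_s(y,\cdot)\,dy\,ds .
\]
The null sets of this measure do not depend on $x$. Poisson processes with equivalent finite intensities have equivalent laws, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
{\bf Step 1: a monotone approximation.} Let $\sigma_n(x)=\min(nx,x^\beta)$. Let $L^n$ be the compensated part of $L$ with $z>1/n$ and $|x|\le n$. The equation with coefficient $\sigma_n$ and noise $L^n$ can be solved path by path. Between atoms it is a heat equation with Lipschitz absorption. At an atom $(s,z,x)$ one adds $z\sigma_n(X_{s-}(x))\delta_x$. Call the solution $X^n=\Phi^n(\mu,N)$.

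Both operations preserve nonnegativity and order. The total mass is a nonnegative local martingale. Since $\sigma_n(x)^\alpha\le x$, \eqref{stable} shows that it is a martingale, that $\E X^n_t=P_t\mu$, and that \eqref{modulus} holds uniformly in $n$. Comparison with the solutions from $\mu\wedge\nu$ and $\mu\vee\nu$ gives
\begin{equation}\label{contr}
\E\|\Phi^n_t(\mu,N)-\Phi^n_t(\nu,N)\|\le\|\mu-\nu\| .
\end{equation}

\medskip\noindent{\bf Step 2: limits are solutions.} The laws of $X^n$ are tight in $D([0,\infty),M(\R))$. Indeed, \eqref{stable} gives Aldous' criterion for each smooth test function. Applied to smooth cutoffs that vanish on large intervals, it also gives compact containment.

Let $(X^n,X^{n'},N)$ converge in law to $(X,X',N)$ along some sequence of pairs $n,n'\to\infty$. Then $N$ is Poisson in the joint filtration. By lower semicontinuity of the total variation norm, the time-integrated form of \eqref{modulus} passes to the limit. So $X$ has a density at almost every time.

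In the stochastic integral against a Schwartz function, replace $\sigma_n(X^n_{s-})$ by $(P_\theta X^n_{s-\theta})^\beta1_{\{s>\theta\}}$, and then $L^n$ by $L^k$. We have $|x^\beta-y^\beta|^\alpha\le|x-y|$, and $\sigma_n\to x^\beta$ uniformly. So by \eqref{stable} and \eqref{modulus} the first error is small in probability for small $\theta$, uniformly in large $n$. For fixed $\theta$ the new coefficient is at most $C_\theta\sup_s\|X^n_s\|^\beta$, so the second error is small for large $k$. The same replacements can be made for $X$.

After these replacements the integral is a finite sum minus a Lebesgue integral, and it is almost surely a continuous function of $(X,N)$. Hence $X$, and likewise $X'$, solves \eqref{spde}. By the criterion of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}, pathwise uniqueness from $\mu$ therefore implies that $\Phi^n(\mu,N)$ converges in probability to the solution.

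\medskip\noindent{\bf Step 3: from one initial measure to all.} Assume pathwise uniqueness from $\mu_0\ne0$. Fix $s>0$, and write $N^s$ for the noise shifted by $s$. For the solution from $\mu_0$, Step 2 and \eqref{modulus} give $\|X^n_s-X_s\|\to0$ in probability. With \eqref{contr} this yields
\begin{equation}\label{star}
\Phi^n_t(X_s,N^s)\longrightarrow X_{s+t}\quad\text{in probability, for each }t>0 .
\end{equation}

Now let $Y$ be any solution from any $\mu\ne0$. Let $\mathbf Q(\xi,\cdot)$ be the conditional law of $(Y_{s+\cdot},N^s)$ given $Y_s=\xi$. For almost every $\xi$ it is the law of a solution from $\xi$ together with its noise. By Lemma \ref{equiv} we can run the solution from $\mu_0$ up to time $s$ and continue it with $\mathbf Q$. The result is again a solution from $\mu_0$, so it satisfies \eqref{star}. By Lemma \ref{equiv} again, the law of $(Y_{s+\cdot},N^s)$ is absolutely continuous with respect to the law of this continuation. So $Y$ satisfies \eqref{star} too.

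For two solutions $Y,Y'$ from $\mu$ with the same noise, \eqref{contr} and Fatou's lemma now give
\[
\E\|Y_{s+t}-Y'_{s+t}\|\le\E\|Y_s-Y'_s\| .
\]
The right side tends to zero as $s\to0$, by \eqref{modulus}. So pathwise uniqueness holds from $\mu$. The case $\mu=0$ is trivial. Let $\Phi$ be a jointly measurable version of the limit in probability of $\Phi^n$. Property (i) passes to the limit.

\medskip\noindent{\bf Step 4: locality.} For (ii), let $N'$ agree with $N$ off $O$ and be an independent copy on $O$. Up to and including the first time at which it charges $O$, the process $\Phi(\mu,N)$ also solves the equation driven by $N'$. Continue it from that time with $\Phi$ and $N'$. By pathwise uniqueness the result is $\Phi(\mu,N')$. By symmetry, the event and the path in (ii) are unchanged when the noise in $O$ is resampled. This proves (ii).

For (iii), stop when one of the two support conditions first fails. Until then the two densities are carried by sets whose intersection has Lebesgue measure zero. So the $\beta$-th power of their sum is the sum of their $\beta$-th powers, and the sum solves \eqref{spde} up to that time. Continue it with $\Phi$ and use pathwise uniqueness.
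\end{proof}

\end{document}
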